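\documentclass[a4paper, 12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Thmint}{Theorem}
\renewcommand{\theThmint}{\Alph{Thmint}}
\newtheorem{Propint}[Thmint]{Proposition}
\newtheorem{Corint}[Thmint]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Cs}{C$^\ast$}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rg}{\mathrm{C}_{\mathrm r}^\ast}
\newcommand{\rc}{\rtimes_{\mathrm r}}
\newcommand{\IB}{\mathbb{B}}
\newcommand{\IK}{\mathbb{K}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}

\title[Property (S) without approximation]
{Wassermann's property (S) does not imply the operator approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L06, 22D25, Secondary 46B28, 46L55, 20E06}
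\keywords{Slice map property, approximation properties, fixed point algebras, amalgamated free products}
\begin{document}

\begin{abstract}
We show that the slice map property for \Cs-subalgebras, known as Wassermann's property (S),
is strictly weaker than the slice map property for closed subspaces.
For a group acting on a finite dimensional CAT(0) cube complex, we prove that the reduced group \Cs-algebra
has property (S) whenever those of the vertex stabilizers do.
We then construct an amalgamated free product of two free groups
whose reduced group \Cs-algebra fails even Grothendieck's approximation property.
Hence the approximation property of Haagerup and Kraus is not preserved by amalgamated free products,
and for exact groups it does not follow from Roe's invariant translation approximation property.
\end{abstract}
\maketitle

\section{Introduction}
By Tomita's commutation theorem, membership in a tensor product of von Neumann subalgebras
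can always be tested with slice maps.
The corresponding problem for \Cs-algebras, which goes back to Tomiyama \cite{Tom}, is more delicate.
Following Wassermann \cite{Was}, we say that a \Cs-algebra $C$ has \emph{property} (S) if
\begin{equation}\label{eq:S}
\{x\in C\otimes D : (\varphi\otimes \id)(x)\in B \text{ for all } \varphi\in C^\ast\}=C\otimes B
\end{equation}
for every \Cs-algebra $D$ and every \Cs-subalgebra $B\subset D$.
Nuclear \Cs-algebras have property (S) \cite{Was}, and property (S) implies exactness.
It is also the right hypothesis for tensor splitting.
By results of Zacharias \cite{Zac01} and Zsid\'o \cite{Zsi},
a unital \Cs-algebra $C$ is simple and has property (S) if and only if, for all unital $D$,
every \Cs-algebra between $C\otimes 1$ and $C\otimes D$ has the form $C\otimes B$.

In practice, property (S) is verified by approximating the identity of $C$ by finite rank maps.
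Kraus \cite{Kra} showed that \eqref{eq:S} holds for all \emph{closed subspaces} $B\subset D$
precisely when $C$ has the strong operator approximation property (SOAP).
The special case $D=\IK(\ell^2)$ characterizes the weaker operator approximation property (OAP).
For a reduced group \Cs-algebra $\rg(\Gamma)$, both are equivalent to the approximation property (AP) of $\Gamma$ \cite{HK}.
Thus
\[\text{SOAP}\ \Longrightarrow\ \text{property (S)}\ \Longrightarrow\ \text{exactness}.\]
Lafforgue and de la Salle \cite{LS} separated the two ends of this chain by showing that $\mathrm{SL}(3,\IZ)$ fails the AP.
Their theorem yields a subspace violating \eqref{eq:S}, so it does not decide property (S).
To our knowledge, it has remained open since Kraus's work whether the first implication can be reversed.
We show that it cannot.

\begin{Thmint}\label{Thm:main}
There is an amalgamated free product of free groups $\Gamma=\IF_2\ast_{\IF_\infty}\IF_3$
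such that $\rg(\Gamma)$ is simple and has property {\rm (S)},
but fails Grothendieck's approximation property as a Banach space.
In particular, $\rg(\Gamma)$ fails the OAP and $\Gamma$ fails the AP.
\end{Thmint}

The AP passes to extensions and free products (see \cite{HK} and Section 12.4 of \cite{BO}),
and exactness passes to amalgamated free products \cite{Dyk}.
Theorem \ref{Thm:main} shows that the AP does not pass to amalgamated free products.
It also gives a simple \Cs-algebra without the OAP for which tensor splitting holds.

Finite rank maps are of no use in proving property (S) for such an algebra.
We deduce it from the following permanence theorem.

\begin{Thmint}\label{Thm:cube}
Let a group $\Gamma$ act by automorphisms on a finite dimensional {\rm CAT(0)} cube complex, for instance on a tree.
Then $\rg(\Gamma)$ has property {\rm (S)} if and only if $\rg(\Gamma_v)$ has property {\rm (S)}
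for every vertex stabilizer $\Gamma_v$.
\end{Thmint}

The complex need not be locally finite, and the action need not be proper or cocompact.
For metrically proper actions the conclusion was known, since the group is then weakly amenable
by Guentner--Higson \cite{GH} and Mizuta \cite{Miz}.

Our starting point is Suzuki's work \cite{Suz20} on fixed point algebras in the Cuntz algebra $\mathcal{O}_2$.
He lets an exact group $\Gamma$ act diagonally on an infinite tensor power, and shifts the tensor factors.
The fixed points in the crossed product have scalar Fourier coefficients, and they form $\rg(\Gamma)$ when $\Gamma$ has the AP.
The AP enters through Proposition 3.4 of \cite{Suz17}, which is still the standard tool
for recognizing subalgebras of crossed products (see e.g.\ \cite{AL}).
The next proposition shows that property (S) is exactly what such arguments require.

\begin{Propint}\label{Prop}
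For a group $\Gamma$, the following are equivalent.
\begin{enumerate}[\upshape (1)]
\item $\rg(\Gamma)$ has property {\rm (S)}.
\item For every inclusion $C_0\subset C$ of $\Gamma$-\Cs-algebras,
each element of $C\rc\Gamma$ with all Fourier coefficients in $C_0$ belongs to $C_0\rc\Gamma$.
\item Whenever $\Gamma$ and another group $\Lambda$ have commuting actions on a \Cs-algebra $C$,
we have $(C\rc\Gamma)^\Lambda=C^\Lambda\rc\Gamma$.
\end{enumerate}
\end{Propint}

For the left and right translation actions on $\ell^\infty(\Gamma)$, the equality in (3) is Roe's
\emph{invariant translation approximation property} (ITAP); see Section 11.5.3 of \cite{Roe}.
Zacharias \cite{Zac06} proved that the AP implies the ITAP, and that for exact groups
the AP is equivalent to the ITAP with operator space coefficients.
Refinements and permanence results appear in \cite{KU}, \cite{UZ}, \cite{Chu}.
Suzuki notes in \cite{Suz17} that the ITAP is undecided for groups without the AP,
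and we know of no earlier example of such a group with the ITAP.

\begin{Corint}\label{Cor}
The conditions in Proposition \ref{Prop}, and hence the ITAP, hold for all one-relator groups,
and for all groups acting on a finite dimensional {\rm CAT(0)} cube complex with vertex stabilizers having the AP.
In particular, there is a finitely generated exact group which has the ITAP but not the AP.
\end{Corint}

One step in our proof has a parallel in \cite{Suz20} (see also Section 3 of \cite{Suz17}): an element with scalar Fourier coefficients
cannot distinguish between \emph{commuting} copies of a coefficient algebra.
We show this for two copies of $c_0(X)$ for a $\Gamma$-set $X$ (Lemma \ref{Lem:copies}).
In a covariant representation, a unitary commuting with $\Gamma$ moves $c_0(X)$ to a second copy,
but the two copies need not commute.
The main new step is to approximate the unitary by operators which factor through two commuting copies.
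This gives a bicommutant theorem (Lemma \ref{Lem:bicom}), which takes the place of finite rank approximation.

Two ingredients are borrowed.
The factorization of radial multipliers in the proof of Theorem \ref{Thm:cube}
follows Bo\.zejko--Picardello \cite{BP}, Buchholz \cite{Buc}, and Mizuta \cite{Miz}.
The obstruction in Theorem \ref{Thm:main} is the trace argument of Enflo \cite{Enf} in the form given by Davie \cite{Dav}.
We build Davie's configuration into the relations of a group.
A related chain of averages underlies \cite{LS}.

\subsection*{Notations}
All groups are discrete.
\begin{itemize}
\item We write $\otimes$ for minimal tensor products (and those of Hilbert spaces), $\rc$ for reduced crossed products,
and $C^\Lambda$ for the fixed point algebra of an action $\Lambda\curvearrowright C$.
\item $\IB(\cH)$ and $\IK(\cH)$ are the algebras of bounded and compact operators on $\cH$.
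The matrix units on $\ell^2(X)$ are denoted by $e_{v,w}$.
\item The canonical unitaries of $\rg(\Gamma)$ are written $\lambda_g$ or $\lambda(g)$, and $\tau$ is the canonical trace.
The Fourier coefficients of $x\in\rg(\Gamma)\otimes D$ are
\[x(g):=(\tau(\lambda_g^\ast\,\cdot\,)\otimes\id)(x)\in D,\quad g\in\Gamma.\]
They determine $x$.
\item We say that a group $\Gamma$ \emph{has} (S) if $\rg(\Gamma)$ has property (S).
\end{itemize}
Our general reference is \cite{BO}.

\section{Proofs, the example, and remarks}

We begin with some standard reductions.
The functionals $\tau(\lambda_g^\ast\,\cdot\,)$ span a norm dense subspace of the predual of the group von Neumann algebra.
The unit ball of this predual is weak-$\ast$ dense in that of $\rg(\Gamma)^\ast$,
and $\varphi\mapsto(\varphi\otimes\id)(x)$ is weak-$\ast$-to-norm continuous on bounded sets.
So for $C=\rg(\Gamma)$, the left side of \eqref{eq:S} equals
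\[F:=\{x\in\rg(\Gamma)\otimes D : x(g)\in B\text{ for all }g\in\Gamma\}.\]
This is a closed self-adjoint subspace containing
\[A:=\rg(\Gamma)\otimes B.\]
Thus $\Gamma$ has (S) if and only if $F=A$ for all inclusions $B\subset D$.
By adjoining a unit to both algebras, one sees that it suffices to consider unital inclusions.
From now on $B\subset D$ is a unital inclusion, and $F$, $A$ are as above.

For a subgroup $H\subset\Gamma$, let $E_H\colon\rg(\Gamma)\otimes D\to\rg(H)\otimes D$ be the canonical conditional expectation.
As $E_H(A)=\rg(H)\otimes B$, property (S) passes to subgroups.
For a left coset $gH$, put $E_{gH}(x):=(\lambda_g\otimes1)E_H((\lambda_g^\ast\otimes1)x)$.
This map keeps the Fourier coefficients on $gH$ and erases the others.
If $H$ has (S), then $E_{gH}(F)\subset A$.

Let $X$ be a $\Gamma$-set, and let $\rho$ be the permutation representation on $\ell^2(X)$.
Fell's absorption principle gives a $\ast$-homomorphism
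\[\Delta_X\colon\rg(\Gamma)\otimes D\to\IB(\ell^2(X))\otimes\rg(\Gamma)\otimes D,\quad
\lambda_g\otimes c\mapsto\rho_g\otimes\lambda_g\otimes c.\]
For $v,w\in X$, denote by $E_{v,w}(x)$ the $(v,w)$-entry of $\Delta_X(x)$.
It is obtained from $x$ by keeping the coefficients on $\{g:gw=v\}$.
This set is empty or is a left coset of the stabilizer of $w$.

Call $X$ \emph{admissible} if all its stabilizers have (S). In this case $E_{v,w}(F)\subset A$.
Given a unital representation $\sigma\colon A\to\IB(\cK)$, we can then define
\[\sigma_X\colon F\to\IB(\ell^2(X)\otimes\cK),\quad \sigma_X(x):=[\sigma(E_{v,w}(x))]_{v,w\in X}.\]
Indeed, every finite corner of $\Delta_X(x)$ is a matrix over $A$ of norm at most $\|x\|$.
The map $\sigma_X$ is linear, contractive, and $\ast$-preserving.
Its restriction to $A$ is the unital representation $(\id\otimes\sigma)\circ\Delta_X$.

In the next two lemmas we fix an admissible $X$ and a unital representation $\sigma$.
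We write $\pi:=\sigma_X$ and $\cH:=\ell^2(X)\otimes\cK$, and we put $P_v:=e_{v,v}\otimes1$.

\begin{Lem}\label{Lem:copies}
Let $f\colon Y\to X$ be a map of $\Gamma$-sets, and put $\pi_Y:=(\pi|_A)_Y$.
For $v\in X$, let $Q_v$ be the projection of $\ell^2(Y)\otimes\cH$ onto $\ell^2(f^{-1}(v))\otimes\cH$.
Let $T\colon\cH\to\ell^2(Y)\otimes\cH$ be a bounded operator such that
\[TP_v=Q_vT\ \text{ for }v\in X,\qquad T\pi(y)=\pi_Y(y)T\ \text{ for }y\in A.\]
Then $T\pi(x)=\pi_Y(x)T$ for all $x\in F$.
\end{Lem}
\begin{proof}
Since (S) passes to subgroups, $Y$ is admissible, so $\pi_Y$ is defined.
Fix $x\in F$ and $v,w\in X$, and put $y:=E_{v,w}(x)\in A$.
We have $E_{v,w}(y)=E_{v,w}(x)$.
If $f(v')=v$ and $f(w')=w$, then $gw'=v'$ implies $gw=v$, and so $E_{v',w'}(y)=E_{v',w'}(x)$.
Therefore
\[P_v\pi(x)P_w=P_v\pi(y)P_w,\qquad Q_v\pi_Y(x)Q_w=Q_v\pi_Y(y)Q_w.\]
It follows that
\begin{align*}
Q_v(T\pi(x)-\pi_Y(x)T)P_w&=TP_v\pi(x)P_w-Q_v\pi_Y(x)Q_wT\\
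&=Q_v(T\pi(y)-\pi_Y(y)T)P_w=0.
\end{align*}
As $\sum_vQ_v=1$ and $\sum_wP_w=1$, the lemma follows.
\end{proof}

\begin{Lem}\label{Lem:bicom}
We have $\pi(F)\subset\pi(A)''$.
\end{Lem}
\begin{proof}
Let $U\in\pi(A)'$ be a contraction, and put $U_{v,w}:=P_vUP_w$.
For $\xi\in\cH$, we have
\begin{equation}\label{eq:sq}
\sum_{v,w}\|U_{v,w}\xi\|^2=\sum_w\|UP_w\xi\|^2\leq\|\xi\|^2,\qquad
\sum_{v,w}\|U_{v,w}^\ast\xi\|^2\leq\|\xi\|^2.
\end{equation}
Let $\epsilon>0$, and let $q_{v,w}$ be the spectral projection of $|U_{v,w}|$ for the interval $(\epsilon,\infty)$.
Then $q_{v,w}\leq P_w$ and $q_{v,w}\leq\epsilon^{-2}U_{v,w}^\ast U_{v,w}$.
Give $Y:=X\times X$ the diagonal action. By \eqref{eq:sq}, the formulas
\[T_\epsilon\xi:=\sum_{v,w}\delta_{(v,w)}\otimes q_{v,w}\xi,\qquad
R\xi:=\sum_{v,w}\delta_{(v,w)}\otimes U_{v,w}^\ast\xi\]
define bounded operators from $\cH$ to $\ell^2(Y)\otimes\cH$.

Each $U_{v,w}$ commutes with $\pi(1\otimes B)$, and the unitary $\pi(\lambda_g\otimes1)$ conjugates $U_{v,w}$ to $U_{gv,gw}$.
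Since $B$ is self-adjoint, the same is true of the families $(U_{v,w}^\ast)$ and $(q_{v,w})$.
Hence both $T_\epsilon$ and $R$ intertwine $\pi(\lambda_g\otimes b)$ with
$\pi_Y(\lambda_g\otimes b)=\rho_g\otimes\rho_g\otimes\pi(\lambda_g\otimes b)$ for $g\in\Gamma$ and $b\in B$.
As $q_{v,w}=q_{v,w}P_w$, Lemma \ref{Lem:copies} applies to $T_\epsilon$ and the second coordinate map $Y\to X$.
As $U_{v,w}^\ast=U_{v,w}^\ast P_v$, it applies to $R$ and the first coordinate map.
The map $\pi_Y$ is the same in both cases. Thus, for $x\in F$,
\[T_\epsilon\pi(x)=\pi_Y(x)T_\epsilon,\qquad R\pi(x^\ast)=\pi_Y(x^\ast)R.\]
Taking adjoints in the second equality, we see that $U_\epsilon:=R^\ast T_\epsilon$ commutes with $\pi(x)$.

We now let $\epsilon\to0$. The operators $U_\epsilon$ need not be uniformly bounded, so we work with one row and one column at a time.
The block
\[Z_{v,w}:=P_v(U-U_\epsilon)P_w=U_{v,w}(1-q_{v,w})\]
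satisfies
\[\|Z_{v,w}\|\leq\epsilon,\qquad Z_{v,w}^\ast Z_{v,w}\leq U_{v,w}^\ast U_{v,w},\qquad Z_{v,w}Z_{v,w}^\ast\leq U_{v,w}U_{v,w}^\ast.\]
Fix $v_0,w_0\in X$, $\xi\in P_{w_0}\cH$, and $\eta\in P_{v_0}\cH$.
By \eqref{eq:sq} and dominated convergence,
\[\|(U-U_\epsilon)\xi\|^2=\sum_v\|Z_{v,w_0}\xi\|^2\to0,\quad
\|(U-U_\epsilon)^\ast\eta\|^2=\sum_w\|Z_{v_0,w}^\ast\eta\|^2\to0.\]
Consequently
\[\langle\pi(x)U\xi,\eta\rangle=\lim_{\epsilon\to0}\langle\pi(x)U_\epsilon\xi,\eta\rangle
=\lim_{\epsilon\to0}\langle\pi(x)\xi,U_\epsilon^\ast\eta\rangle=\langle U\pi(x)\xi,\eta\rangle.\]
Such vectors span a dense subspace of $\cH$, so $U$ commutes with $\pi(x)$.
\end{proof}

Let $V$ be the vertex set of a CAT(0) cube complex of dimension at most $N$, where $N\geq1$.
Let $d$ be the edge path metric on $V$. The \emph{interval} between $a,b\in V$ is
\[[a,b]:=\{v\in V:d(a,v)+d(v,b)=d(a,b)\}.\]
We need three known facts, none of which requires local finiteness.
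They are elementary for trees, which is the only case used in Theorem \ref{Thm:main}.
\begin{enumerate}
\item[(C1)] For $a,b,c\in V$, the set $[a,b]\cap[b,c]\cap[c,a]$ consists of one vertex, called the median \cite{Che}.
\item[(C2)] The kernel $d$ is conditionally negative definite \cite{NR}.
Hence $r^d$ is positive definite for $0<r<1$.
\item[(C3)] Every interval embeds isometrically into $\IZ^N$ with the $\ell^1$-metric \cite{BCGNW}.
In particular, intervals are finite.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{Thm:cube}]
We have seen that (S) passes to subgroups. Conversely, assume that all vertex stabilizers have (S).
We must show that $F=A$.

Fix $o\in V$, and write $|v|:=d(o,v)$ and $|g|:=|go|$.
Let $\partial v$ be the set of neighbors of $v$ which are closer to $o$ than $v$ is.
As $\partial v\subset[o,v]$, (C3) gives $\sharp\partial v\leq2N$.
Let $X$ be the $\Gamma$-set of all pairs $(v,I)$, where $v\in V$ and $I$ is a finite, possibly empty, set of neighbors of $v$.
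The stabilizer of $(v,I)$ lies in $\Gamma_v$, so $X$ is admissible.

We first factor the projections onto spheres through $\Delta_X$.
For $j\geq0$, define $J_j^\pm\colon\ell^2(V)\to\ell^2(X)$ by
\[J_j^\pm\delta_v:=\sum_{I\subset\partial v}(\pm1)^{\sharp I}\delta_{(v,I)}\quad\text{if }|v|=j,\]
and $J_j^\pm\delta_v:=0$ otherwise. Then $\|J_j^\pm\|\leq2^N$.
The $(v,w)$-entry of $(J_j^-)^\ast\rho_gJ_k^+$ vanishes unless $|v|=j$, $|w|=k$, and $gw=v$.
In that case it equals
\[\sum_{I\subset\partial v\cap g(\partial w)}(-1)^{\sharp I},\]
which is $1$ if $\partial v\cap g(\partial w)$ is empty and $0$ otherwise.
The set $\partial v\cap g(\partial w)$ consists of the neighbors of $v$ which are closer than $v$ to both $o$ and $go$.
If $v\in[o,go]$, it is empty by the triangle inequality.
If $v\notin[o,go]$, it contains the first step of any geodesic from $v$ to the median of $o$, $go$, $v$.
Hence
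\begin{equation}\label{eq:J}
(J_j^-)^\ast\rho_gJ_k^+=\sum_{v\in[o,go],\ |v|=j}e_{v,g^{-1}v}\quad\text{if }|g|=j+k,
\end{equation}
and this operator is zero if $|g|\neq j+k$.
In both cases it has finite rank. Therefore
\[M_{j,k}(x):=((J_j^-)^\ast\otimes1)\Delta_X(x)(J_k^+\otimes1)\]
defines a bounded map from $\rg(\Gamma)\otimes D$ into $\IK(\ell^2(V))\otimes\rg(\Gamma)\otimes D$.
Each entry of $M_{j,k}(x)$ is a finite signed sum of entries of $\Delta_X(x)$,
and $M_{j,k}(x)$ is the norm limit of its finite corners. This yields
\begin{equation}\label{eq:M}
M_{j,k}(F)\subset\IK(\ell^2(V))\otimes A.
\end{equation}

Next define $W_j\colon\ell^2(\Gamma)\to\ell^2(V)\otimes\ell^2(\Gamma)$ by
\[W_j\delta_h:=\sum_{v\in[o,ho],\ |v|=j}\delta_v\otimes\delta_h.\]
By (C3), $\|W_j\|^2\leq(2j+1)^N$.
For $y\in\IK(\ell^2(V))\otimes\rg(\Gamma)\otimes D$, put
\[\Theta_{j,k}(y):=(W_j^\ast\otimes1)y(W_k\otimes1)\in\IB(\ell^2(\Gamma))\otimes D,\]
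and set $\Phi_n:=\sum_{j+k=n}\Theta_{j,k}\circ M_{j,k}$. We claim that
\begin{equation}\label{eq:Phi}
\Phi_n(\lambda_g\otimes c)=
\begin{cases}\lambda_g\otimes c&\text{if }|g|=n,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
The second case is clear. Suppose that $|g|=n$, and let $v\in[o,go]$ with $|v|=j$.
Then $|g^{-1}v|=n-j$. So the operator $W_j^\ast(e_{v,g^{-1}v}\otimes\lambda_g)W_{n-j}$ sends $\delta_h$ to $\delta_{gh}$
if $v\in[go,gho]\cap[o,gho]$, and to $0$ otherwise.
By (C1), for each $h$ the first alternative occurs for exactly one $v\in[o,go]$.
Summing over $v$ and using \eqref{eq:J}, we obtain \eqref{eq:Phi}.

By construction, $\|\Phi_n\|\leq(n+1)4^N(2n+1)^N$.
Thus $\sum_nr^n\Phi_n$ converges in norm for $0<r<1$.
By \eqref{eq:Phi} and (C2), the sum is the multiplier of the positive definite function $g\mapsto r^{|g|}$, tensored with $\id_D$.
These maps are contractive, so they converge pointwise to the identity as $r\to1$.
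It therefore suffices to prove that $\Phi_n(F)\subset A$ for every $n$.

Let $\varphi$ be a bounded functional on $\IB(\ell^2(\Gamma))\otimes D$ which vanishes on $A$.
Let $\sigma\colon A\to\IB(\cK)$ be the universal representation.
Every nondegenerate representation of $\IK(\ell^2(V))\otimes A$ is contained in a multiple of $\id\otimes\sigma$.
Hence there are normal functionals $\omega_{j,k}$ on $\IB(\ell^2(V)\otimes\cK)$ with
\[\varphi\circ\Theta_{j,k}=\omega_{j,k}\circ(\id\otimes\sigma)\quad\text{on }\IK(\ell^2(V))\otimes A.\]
Define a normal functional $\omega$ on $\IB(\ell^2(X)\otimes\cK)$ by
\[\omega(Z):=\sum_{j+k=n}\omega_{j,k}\bigl(((J_j^-)^\ast\otimes1)Z(J_k^+\otimes1)\bigr).\]
By \eqref{eq:M} and a comparison of matrix entries,
\[\varphi(\Phi_n(x))=\omega(\sigma_X(x))\quad\text{for all }x\in F.\]
Since $\Phi_n(A)\subset A$ by \eqref{eq:Phi}, $\omega$ vanishes on $\sigma_X(A)$.
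Being normal, it vanishes on $\sigma_X(A)''$.
Lemma \ref{Lem:bicom} now shows that $\varphi$ vanishes on $\Phi_n(F)$.
By the Hahn--Banach theorem, $\Phi_n(F)\subset A$.
\end{proof}

To construct the group in Theorem \ref{Thm:main}, we use a standard estimate for random trigonometric polynomials (cf.~\cite{Dav}).

\begin{Lem}\label{Lem:random}
There is a constant $\kappa>0$ with the following property.
For every integer $M\geq1$, one can partition $\{1,\ldots,5M\}$ into a set $\Omega$ of size $M$ and a set $\Omega'$ of size $4M$ so that
\[f(z):=\frac{1}{M}\sum_{m\in\Omega}z^m-\frac{1}{4M}\sum_{m\in\Omega'}z^m\]
satisfies $|f(z)|\leq\kappa M^{-1/3}$ for all $z\in\IT$.
\end{Lem}
\begin{proof}
We always have $|f|\leq2$, so we may assume that $M$ is large.
Cut $\{1,\ldots,5M\}$ into $M$ blocks of size five.
Form $\Omega$ by choosing one point from each block, uniformly and independently.
For fixed $z\in\IT$, the value $f(z)$ is a sum of $M$ independent random variables of mean zero and modulus at most $2/M$.
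Hoeffding's inequality, applied to the real and imaginary parts, gives
\[\mathbb{P}\bigl(|f(z)|>2M^{-1/3}\bigr)\leq4\exp(-M^{1/3}/8).\]
For large $M$ the right side is less than $M^{-2}$.
Then some choice of $\Omega$ gives $|f|\leq2M^{-1/3}$ at all $M^2$-th roots of unity.
As $|f'|\leq10M$ on $\IT$, this choice satisfies $|f|\leq2M^{-1/3}+10\pi/M$ on $\IT$.
\end{proof}

Recall that a Banach space has \emph{Grothendieck's approximation property}
if its identity map can be approximated by bounded finite rank operators, uniformly on compact sets.
The OAP of a \Cs-algebra $C$ implies this property.
Indeed, $C\otimes\IK(\ell^2)$ contains all null sequences in $C$,
and every compact set lies in the closed convex hull of a null sequence.

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Take disjoint sets $L_0,L_1,\ldots$ with $\sharp L_n=2^n$, and let $L$ be their union.
Call $v\in L_n$ even or odd according to the parity of $n$.
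Make $L$ into a graph by joining every point of $L_n$ to every point of $L_{n+1}$.
For $n\geq1$, apply Lemma \ref{Lem:random} with $M=2^{n-1}$ to get sets $\Omega_n$, $\Omega_n'$ and a polynomial
\[f_n(z)=\sum_mc_{n,m}z^m,\qquad\sup_{z\in\IT}|f_n(z)|\leq\kappa2^{-(n-1)/3}.\]
For $v\in L_n$, choose a function $m(v,\cdot)$ on the neighbors of $v$
which maps $L_{n-1}$ bijectively onto $\Omega_n$ and $L_{n+1}$ bijectively onto $\Omega_n'$.
For $v\in L_0$, let $m(v,\cdot)$ be a bijection from $L_1$ onto $\{1,2\}$.
In all cases $m(v,\cdot)$ is injective and takes positive values.

Let $H_1$ and $H_2$ be free groups with bases $(s_v)_{v\in L}$ and $(t_v)_{v\in L}$.
For each edge $(a,b)$ with $a$ even and $b$ odd, put
\[k_{a,b}:=s_a^{-1}s_b^{m(b,a)}\in H_1,\qquad l_{a,b}:=t_a^{m(a,b)}t_b^{-1}\in H_2.\]
We claim that the family $(l_{a,b})$ is free.
Take a nonempty reduced word in these elements, and write it out in the letters $t_v$.
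Powers of the same letter can be adjacent only in subwords of the following two types:
\begin{align*}
l_{a,b}\,l_{a',b}^{-1}&=t_a^{m(a,b)}\,t_{a'}^{-m(a',b)}&&(a\neq a'),\\
l_{a,b}^{-1}\,l_{a,b'}&=t_b\,t_a^{m(a,b')-m(a,b)}\,t_{b'}^{-1}&&(b\neq b').
\end{align*}
Carry out all these simplifications.
The first type brings together powers of two distinct letters.
The second type merges two powers of $t_a$ into a nonzero power, and each original power takes part in at most one merger.
What remains is a nonempty product of nonzero powers in which adjacent letters are distinct.
This proves the claim.
Since $k_{a,b}^{-1}=(s_b^{-1})^{m(b,a)}(s_a^{-1})^{-1}$, the same argument with the parities exchanged shows that $(k_{a,b})$ is free.

Embed each of $H_1$, $H_2$ into a copy of $\IF_2$.
Let $\Gamma_0$ be the amalgamated free product of these two copies along the identifications $k_{a,b}=l_{a,b}$, and put
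\[\Gamma:=\Gamma_0\ast\IZ\cong\IF_2\ast_{\IF_\infty}\IF_3.\]
As $\Gamma$ is a free product of two infinite groups, $\rg(\Gamma)$ is simple \cite{PS}.
Free groups act freely on trees, so they have (S) by Theorem \ref{Thm:cube}.
Applying that theorem again to the Bass--Serre tree of $\IF_2\ast_{\IF_\infty}\IF_3$, we conclude that $\Gamma$ has (S).

It remains to disprove Grothendieck's approximation property.
The relation $k_{a,b}=l_{a,b}$ allows us to define
\[g_{a,b}=g_{b,a}:=s_at_a^{m(a,b)}=s_b^{m(b,a)}t_b\in\Gamma.\]
Put $(p_v,h_v,p_v'):=(s_v,t_v,e)$ for even $v$, and $(p_v,h_v,p_v'):=(e,s_v,t_v)$ for odd $v$.
Then $h_v$ has infinite order, and
\begin{equation}\label{eq:coset}
g_{v,w}=p_vh_v^{m(v,w)}p_v'\quad\text{for every neighbor $w$ of $v$.}
\end{equation}
For $n\geq1$, $v\in L_n$, and $z\in\IT$, set
\[x_{v,z}:=\sum_mc_{n,m}z^m\lambda(p_vh_v^mp_v')=\lambda(p_v)f_n(z\lambda(h_v))\lambda(p_v').\]
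Since $\|x_{v,z}\|\leq\kappa2^{-(n-1)/3}$, the set
\[\mathcal{C}:=\{0\}\cup\{\lambda(g_{v,w}):v\in L_0,\,w\in L_1\}\cup\{n^2x_{v,z}:n\geq1,\,v\in L_n,\,z\in\IT\}\]
is compact.
For a bounded operator $T$ on $\rg(\Gamma)$, put $\|T\|_{\mathcal{C}}:=\sup_{x\in\mathcal{C}}\|Tx\|$ and
\[\psi_T(g):=\tau(\lambda_g^\ast T(\lambda_g)),\qquad
\beta_n(T):=\frac{1}{2^n\cdot2^{n+1}}\sum_{v\in L_n}\sum_{w\in L_{n+1}}\psi_T(g_{v,w}).\]
Clearly $|\beta_0(T)|\leq\|T\|_{\mathcal{C}}$.
For $n\geq1$, \eqref{eq:coset} and the choice of $m(v,\cdot)$ give
\begin{equation}\label{eq:diff}
\beta_{n-1}(T)-\beta_n(T)=\frac{1}{2^n}\sum_{v\in L_n}\sum_mc_{n,m}\psi_T(p_vh_v^mp_v').
\end{equation}
Let $\chi_{v,z}$ be the character of $\rg(\langle h_v\rangle)\cong C(\IT)$ which sends $\lambda(h_v)$ to $\bar z$.
Then
\[\varphi_{v,z}(y):=\chi_{v,z}\bigl(E_{\langle h_v\rangle}(\lambda(p_v)^\ast y\lambda(p_v')^\ast)\bigr)\]
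is a contractive functional on $\rg(\Gamma)$.
With $dz$ the Haar probability measure, $\int_\IT z^m\varphi_{v,z}(y)\,dz$ is the Fourier coefficient of $y$ at $p_vh_v^mp_v'$.
So the inner sum in \eqref{eq:diff} equals $\int_\IT\varphi_{v,z}(Tx_{v,z})\,dz$, and hence
\[|\beta_{n-1}(T)-\beta_n(T)|\leq n^{-2}\|T\|_{\mathcal{C}}.\]
Consequently $\beta(T):=\lim_n\beta_n(T)$ exists, is linear in $T$, and satisfies $|\beta(T)|\leq3\|T\|_{\mathcal{C}}$.

We have $\beta(\id)=1$.
Now let $T=\varphi(\cdot)y$ have rank one. Then $|\psi_T(g)|\leq\|\varphi\||y(g)|$, and $\sum_g|y(g)|^2\leq\|y\|^2$.
For fixed $v$, the elements $g_{v,w}$ are pairwise distinct by \eqref{eq:coset}.
The Cauchy--Schwarz inequality thus gives
\[|\beta_n(T)|\leq2^{-(n+1)/2}\|\varphi\|\|y\|.\]
So $\beta$ vanishes on all finite rank operators $T$, and each of them satisfies $\|\id-T\|_{\mathcal{C}}\geq1/3$.
Therefore $\rg(\Gamma)$ fails Grothendieck's approximation property, and hence the OAP.
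By Theorem 2.1 of \cite{HK}, $\Gamma$ fails the AP.
\end{proof}

\begin{Rem}
Let $\Gamma$ be as in Theorem \ref{Thm:main}.
By \cite{Kra}, there is $x\in\rg(\Gamma)\otimes\IK(\ell^2)$ which does not lie in $\rg(\Gamma)\otimes E$,
where $E$ is the closed linear span of its Fourier coefficients.
In contrast, for any $D$, every $x\in\rg(\Gamma)\otimes D$ is a limit of finite sums $\sum_g\lambda_g\otimes b_g$
in which each $b_g$ is a $\ast$-polynomial in the Fourier coefficients of $x$.
Thus Fourier series over $\Gamma$ can always be summed, but in general only by non-linear methods.
\end{Rem}

The last implication in the next proof uses the shift argument of \cite{Suz20},
with the infinite tensor product replaced by an amalgamated free product.

\begin{proof}[Proof of Proposition \ref{Prop}]
(1)$\Rightarrow$(2).
Let $u_g$ denote the canonical unitaries of the crossed product.
By Fell's absorption principle, there is a $\ast$-homomorphism
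\[\iota\colon C\rc\Gamma\to\rg(\Gamma)\otimes(C\rc\Gamma),\quad cu_g\mapsto\lambda_g\otimes cu_g.\]
Represent $C\rc\Gamma$ regularly on $\ell^2(\Gamma)\otimes\cH$.
Compression by the isometry $\delta_h\otimes\xi\mapsto\delta_h\otimes\delta_h\otimes\xi$ gives a contraction $\Psi$
which sends $\lambda_h\otimes cu_g$ to $cu_g$ if $h=g$, and to $0$ otherwise. In particular $\Psi\circ\iota=\id$.
If $x$ has Fourier coefficients $x_g\in C_0$, then $\iota(x)(g)=x_gu_g\in C_0\rc\Gamma$.
By (1), $\iota(x)\in\rg(\Gamma)\otimes(C_0\rc\Gamma)$. Applying $\Psi$, we get $x\in C_0\rc\Gamma$.

(2)$\Rightarrow$(3).
The group $\Lambda$ acts on $C\rc\Gamma$ coefficientwise, so a fixed point has its Fourier coefficients in $C^\Lambda$.

(3)$\Rightarrow$(1).
Let $C$ be the full free product of copies $D_k$, $k\in\IZ$, of $D$, amalgamated over $B$.
The $\ast$-homomorphism $C\to D$ which is the identity on each copy shows that $D=D_0$ embeds into $C$.
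Let $\IZ$ act on $C$ by the shift $\gamma$, which maps $D_k$ to $D_{k+1}$.

We show that $C^\IZ=B$.
Let $\pi$ be the universal representation of $C$, and let $u\in\pi(B)'$ be a unitary.
There is a representation $\pi'$ of $C$ which equals $\pi$ on $D_k$ for $k\leq0$ and $u\pi(\cdot)u^\ast$ on $D_k$ for $k>0$.
If $y$ lies in the algebra generated by finitely many $D_k$, then for large $n$,
\[\pi'(\gamma^{-n}(y))=\pi(\gamma^{-n}(y)),\qquad\pi'(\gamma^n(y))=u\pi(\gamma^n(y))u^\ast.\]
Approximating $c\in C^\IZ$ by such elements $y$, we find that $\pi(c)=\pi'(c)=u\pi(c)u^\ast$.
Thus $\pi(c)\in\pi(B)''$, and the Hahn--Banach theorem gives $c\in B$.

Let $\Gamma$ act trivially on $C$.
Every $x\in F\subset\rg(\Gamma)\otimes C$ is fixed by $\id\otimes\gamma$, because its Fourier coefficients are fixed by $\gamma$.
By (3), $x\in\rg(\Gamma)\otimes C^\IZ=A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
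Groups with the AP have (S) by Theorem 2.1 of \cite{HK}.
So the statement on cube complexes follows from Theorem \ref{Thm:cube}.

For one-relator groups, we use induction on the length of the cyclically reduced relator.
If it involves at most one generator, the group is a free product of a finite cyclic group and a free group.
It then acts on a tree with finite stabilizers, and so has (S).
Otherwise, by the Magnus--Moldavanskii construction (Section IV.5 of \cite{LyS}),
the group embeds into an HNN extension of a one-relator group with a shorter relator.
This HNN extension has (S) by the induction hypothesis and Theorem \ref{Thm:cube}, and (S) passes to subgroups.

Finally, the group in Theorem \ref{Thm:main} is finitely generated and fails the AP.
As it has (S), it is exact and has the ITAP.
\end{proof}

\begin{Rem}
The class of groups with (S) is also closed under directed unions and extensions.
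For a directed union $\Gamma=\bigcup_iH_i$, this follows from the convergence $E_{H_i}(x)\to x$.
For extensions, let $H\subset\Gamma$ be a normal subgroup such that $H$ and $\Gamma/H$ have (S), and let $x\in F$.
Then $\Delta_{\Gamma/H}(x)$ lies in $\rg(\Gamma/H)\otimes\rg(\Gamma)\otimes D$, and its Fourier coefficient at $gH$ is $E_{gH}(x)\in A$.
Hence it lies in $\rg(\Gamma/H)\otimes A$.
Compressing by the isometry $\delta_h\mapsto\delta_{hH}\otimes\delta_h$, we obtain $x\in A$.
\end{Rem}

\begin{Rem}
By Proposition \ref{Prop}, the fixed point algebra constructed in the proof of the main theorem of \cite{Suz20}
is exactly $\rg(\Gamma)$ for every countable group $\Gamma$ with (S).
The AP is therefore not necessary for this equality.
Theorem \ref{Thm:cube} gives no information on $\mathrm{SL}(3,\IZ)$,
since a group with property (T) has a fixed point whenever it acts on a finite dimensional CAT(0) cube complex \cite{NR}.
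\end{Rem}

\end{document}
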